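\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Bot}{bot}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\spn}{span}

\title{Free-by-solvable groups with many relators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated group of cohomological dimension two has a free term in its rational derived series if and only if it is residually rationally solvable and its second $L^2$-Betti number vanishes.
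The method also gives a test, read from a presentation, which needs no residual hypothesis.
We deduce that a random group with $r$ generators and $k$ relators is free-by-solvable with asymptotic probability $1$ if $k<r$ and $0$ otherwise, and that the group of every alternating knot is free-by-solvable.
\end{abstract}

\maketitle

\section{Introduction}

Baumslag \cite{Ba} proved that a group with a single positive relator is residually solvable.
Koch-Hyde, O'Connor and Olive recently extended his theorem:

\begin{theorem}[\cite{KOO}]\label{thm:KOO}
If some generator occurs in the word $w$, and occurs only with positive exponents, then $\langle X\mid w\rangle$ is free-by-solvable.
\end{theorem}

Here a group is \emph{free-by-solvable} if it has a free normal subgroup with solvable quotient.
Such a group is residually solvable.
The free subgroups in this paper will come from the following series.

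\begin{definition}
The \emph{rational derived series} of $G$ is given by $G_\Q^{(0)}=G$ and
\[
G_\Q^{(d+1)}=\ker\bigl(G_\Q^{(d)}\to H_1(G_\Q^{(d)};\Q)\bigr).
\]
We call $G$ \emph{residually $\Q$-solvable} if the intersection $G_\Q^{(\omega)}$ of this series is trivial.
\end{definition}

Theorem~\ref{thm:KOO} rests on work of Linton, which includes the following equivalence.

\begin{theorem}[{\cite[Cor.~1.2]{Li}}]\label{thm:Linton}
A one-relator group $G$ is residually $\Q$-solvable if and only if $G_\Q^{(d)}$ is free for some $d$.
\end{theorem}

Linton finds a cover in which the relator lifts to an embedded loop, and collapses that cover to a graph.
This depends on having only one relator, so it leaves a question.

\begin{question}\label{q:which}
Which two-dimensional groups have a free term in their rational derived series?
\end{question}

There are two obstructions.
The group must be residually $\Q$-solvable, and its second $L^2$-Betti number $b_2^{(2)}$ must vanish.
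The second rules out $F_2\times F_2$, but never arises for one-relator groups \cite{DL}.
Converses are known under stronger residual hypotheses.
Fisher \cite{Fi} treated RFRS groups, Fisher and Klinge \cite{FK} treated residually (poly-$\Z$ and virtually nilpotent) groups, and Fisher and S\'anchez-Peralta \cite{FS} treated all residually poly-$\Z$ groups.
The quotients in these theorems are polycyclic, which excludes groups as simple as $BS(1,2)$.
We show that the two obstructions are the only ones.

\begin{theorem}[Main result]\label{thm:main}
Let $G$ be a finitely generated group of cohomological dimension at most two.
Then $G_\Q^{(d)}$ is free for some $d$ if and only if $G$ is residually $\Q$-solvable and $b_2^{(2)}(G)=0$.
\end{theorem}

The method can also be used to \emph{prove} residual solvability.
Our first application is to random groups.

\begin{question}\label{q:random}
How likely is a random group with $r$ generators and $k$ relators to be residually solvable, or free-by-solvable?
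\end{question}

For $k=1$ and residual solvability this is asked in \cite{KOO}, following \cite{BDK}.
The critical case is deficiency one, $k=r-1$.
There the group is free-by-cyclic with positive asymptotic probability \cite{KKW}, but already for $r=2$ the probability of fibring stays away from $1$ \cite{DT}.
Fisher has recently shown that the group is \emph{virtually} free-by-cyclic with asymptotic probability $1$ (see \cite[\S5.5]{TS}).
This does not give residual solvability, since the finite quotient involved need not be solvable.

\begin{theorem}\label{thm:random}
Fix $r\geq2$ and $k\geq1$.
Choose $w_1,\dots,w_k$ independently and uniformly among the reduced words of length at most $n$ in $F_r$, and let $G=\langle x_1,\dots,x_r\mid w_1,\dots,w_k\rangle$.
With probability tending to $1$ as $n\to\infty$:
\begin{itemize}
\item if $k<r$, then $G_\Q^{(d)}$ is free for some $d$, so $G$ is residually solvable;
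\item if $k\geq r$, then $G$ is not free-by-solvable.
\end{itemize}
\end{theorem}

Our second application is to knots.
In 1976 Mayland and Murasugi \cite{MM} showed that an alternating knot has a residually solvable group if the leading coefficient of its Alexander polynomial is a prime power.
Two-bridge knots are covered by work of Johnson \cite{Jo}.
To our knowledge the general alternating case was open.

\begin{theorem}\label{thm:knots}
The group of every alternating knot, and of every positive knot, is free-by-solvable.
\end{theorem}

\section{Methods}

We will prove two theorems which imply those above.
The first is a version of the main result in every dimension.

\begin{definition}
A \emph{$\Q$-chain} in $G$ is a sequence $G=G_0\geq G_1\geq\cdots$ of normal subgroups of $G$ with every $G_j/G_{j+1}$ torsion-free abelian.
It is \emph{residual} if $\bigcap_jG_j=1$.
\end{definition}

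The rational derived series is a $\Q$-chain.
We do not ask the factors to be finitely generated, or even of finite rank.

\begin{theorem}\label{thm:drop}
Let $G$ be a countable group with a residual $\Q$-chain $(G_j)$.
Suppose that $\Q$ has a projective resolution $0\to P_n\to\dots\to P_0\to\Q\to0$ over $\Q G$, where $n\geq1$ and $P_n$ is finitely generated.
Then $b_n^{(2)}(G)=0$ if and only if $\cd_\Q G_d<n$ for some $d$.
\end{theorem}

The second concerns presentations
\begin{equation}\label{eq:pres}
G=\langle t,a_1,\dots,a_r\mid w_1,\dots,w_k\rangle,\qquad 1\leq k\leq r,
\end{equation}
in which each $w_i$ is a non-empty word in the letters $a_{j,h}^{\pm1}$, where $a_{j,h}=t^ha_jt^{-h}$.

\begin{definition}
The \emph{height} of $a_{j,h}^{\pm1}$ is $h$.
We write $\Top(w)$ and $\Bot(w)$ for the greatest and least heights in a word $w$, and $\wid(w)$ for their difference.
The \emph{span} of a non-zero Laurent polynomial, or of a non-zero row of them, is the greatest exponent present minus the least.

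The \emph{Alexander matrix} $M$ of \eqref{eq:pres} is the $k\times r$ matrix over $\Q[t^{\pm1}]$ in which the coefficient of $t^h$ in $M_{ij}$ is the exponent sum of $a_{j,h}$ in $w_i$.
Let $\Delta$ be the determinant of its first $k$ columns.
If $\Delta\neq0$, the \emph{defect} of the presentation is
\[
\delta=\sum_{i=1}^k\wid(w_i)-\spn(\Delta)\geq0.
\]
\end{definition}

\begin{definition}
Let $\lambda\geq\delta$ be an integer.
A word $w$ is \emph{$(\delta,\lambda)$-peaked} if:
\begin{itemize}
\item every letter lying between two letters of height at least $\Top(w)-\delta$ has height at least $\Top(w)-\lambda$;
\item every letter lying between two letters of height at most $\Bot(w)+\delta$ has height at most $\Bot(w)+\lambda$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:test}
Suppose that \eqref{eq:pres} has $\Delta\neq0$ and defect $\delta$.
Suppose that for some $\lambda\geq\delta$, every $w_i$ is $(\delta,\lambda)$-peaked and has width greater than $\lambda+2\delta$.
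Then $G_\Q^{(d)}$ is free for some $d$.
\end{theorem}

Unlike the minimum conditions of \cite{SS,KKW}, this allows a relator to reach its extreme heights many times, and allows different relators to agree near their extremes.
Some condition on peaks is needed.
If $u=a_{1,0}a_{1,m}$, then the relator $u[u,tut^{-1}]$ has width $m+1$ and defect $1$, but the normal closure of $u$ is a non-trivial perfect subgroup.

We now collect our tools.
Modules are left modules, vectors are rows, and matrices act on the right.
A group with a residual $\Q$-chain is locally indicable, so it has a \emph{Linnell division ring}:

\begin{theorem}[{\cite{JL}; see also \cite{Ln} and \cite[Ch.~10]{Lu}}]\label{thm:Linnell}
Each locally indicable group $H$ has a division ring $\D_H\supseteq\Q H$, generated by $\Q H$ as a division ring and natural under group isomorphisms, with the following properties.
\begin{enumerate}
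\item[(a)] If $L\leq H$, the division subring generated by $\Q L$ is $\D_L$.
Elements of $H$ from distinct cosets $Lh$ are left linearly independent over $\D_L$.
\item[(b)] $b_n^{(2)}(H)=\dim_{\D_H}H_n(H;\D_H)$.
\item[(c)] If $H$ is finitely generated and free, the rank over $\D_H$ of a matrix over $\Q H$ is at least the rank of its image under the augmentation $\Q H\to\Q$.
\end{enumerate}
\end{theorem}

Part (c) holds because $\D_H$ is then the universal field of fractions of $\Q H$.

\begin{theorem}\label{thm:tools}
The following hold.
\begin{enumerate}
\item[(a)] \textup{(Strebel \cite{St})} Let $\Gamma$ have a finite normal series with torsion-free abelian factors.
A map of free $\Q\Gamma$-modules, of any rank, is injective if it becomes injective on applying $\Q\otimes_{\Q\Gamma}-$.
\item[(b)] \textup{(Stallings, Swan \cite{Sw})} A torsion-free group with $\cd_\Q\leq1$ is free.
\item[(c)] \textup{(Gaboriau \cite[Thm.~6.6]{Ga})} If $G$ is countable, $G/N$ is amenable and $b_n^{(2)}(N)=0$, then $b_n^{(2)}(G)=0$.
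\item[(d)] \textup{(Jaikin-Zapirain and Linton \cite[Thm.~3.10]{JZL})} A finitely generated locally indicable group of cohomological dimension at most two with $b_2^{(2)}=0$ is of type $\mathrm{FP}(\Q)$.
\end{enumerate}
\end{theorem}

When $G/N$ is finite, (c) is just the multiplicativity of $L^2$-Betti numbers.

Finally, we will use Malcev--Neumann series \cite{Ne}.
Let $L$ be locally indicable, and let $N$ be a normal subgroup with $A=L/N$ torsion-free abelian.
Fix coset representatives $g_a$ for $a\in A$.
By Theorem~\ref{thm:Linnell}(a), the ring $\bigoplus_a\D_Ng_a$ is a crossed product of $\D_N$ with $A$.
It is an Ore domain, and its field of fractions is $\D_L$.

By an \emph{order} on $A$ we mean a translation-invariant total order.
For each order, the formal sums $\sum_az_ag_a$ with $z_a\in\D_N$ and well-ordered support form a division ring, which therefore contains $\D_L$.
So each $z\in\D_L$ has an \emph{expansion} for that order.
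If $z\neq0$ and $a$ is the least element of the support, we call $z_ag_a$ the \emph{leading term} and $z_a$ the \emph{leading coefficient}.
We record two facts.
\begin{enumerate}
\item[(E1)] Write $z=pq^{-1}$ with $p,q$ finite sums.
Every expansion of $z$ is supported in the subgroup generated by the supports of $p$ and $q$.
Its leading term is a term of $p$ times the inverse of a term of $q$.
In particular, $z$ has only finitely many leading terms as the order varies.
\item[(E2)] Let $R\supseteq\Q N$ be a subring of $\D_N$ invariant under conjugation by $L$.
The series with coefficients in $R$ form a ring.
Such a series is a unit of that ring if its leading coefficient is a unit of $R$, as one sees by summing a geometric series.
\end{enumerate}

Expanding elements of $\D_H$ along a residual chain, by induction on nested inverses, is an idea of Kielak \cite{Ki}, recast in terms of orders by Okun and Schreve \cite{OS}.
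Combining two opposite expansions to lower cohomological dimension is an idea of Fisher \cite{Fi}.
What we add is a way to cut an expansion down to a finite sum when $A$ has infinite rank.
This lets us solve linear systems over $\Q H$ at the price of being linear only over a deep term of the chain.

\section{Results}

The cutting is done by reading each coefficient in a different order.

\begin{lemma}\label{lem:cut}
Let $L$, $N$ and $A$ be as above.
There is a $\Q N$-linear map $\tau:\D_L\to\bigoplus_a\D_Ng_a$ which is the identity on $\Q L$, such that every coefficient of $\tau(z)$ is a coefficient of some expansion of $z$.
\end{lemma}
\begin{proof}
Choose a basis of $A\otimes\Q$ and declare it orthonormal.
A finitely generated subgroup of $A$ has only finitely many points in any ball.
Fix an order $\prec$ on $A$.
For $a\in A$, define an order by putting $b<_ac$ if $\langle a,b\rangle>\langle a,c\rangle$, or if these numbers are equal and $b\prec c$.
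Let $z_a$ be the coefficient of $g_a$ in the expansion of $z$ for $<_a$, and put
\[
\tau(z)=\sum_{a\in A}z_ag_a.
\]

We check that this sum is finite.
Suppose $z_a\neq0$, and let $b$ be the position of the leading term of $z$ for $<_a$.
Then $b\leq_aa$, so $\langle a,a\rangle\leq\langle a,b\rangle$, and hence $\|a\|\leq\|b\|$.
By (E1), $b$ lies in a finite set and $a$ lies in a finitely generated subgroup, both depending only on $z$.
So there are finitely many such $a$.

Each map $z\mapsto z_a$ is $\Q N$-linear.
An element of $\Q L$ is its own expansion for every order, so $\tau$ fixes it.
\end{proof}

The coefficients of $\tau(z)$ still lie in a division ring.
To push them into the group ring we keep track of the inverses they involve.
Fix a group $H$ with a residual $\Q$-chain $(H_j)$.

\begin{definition}
A \emph{tower} of length $\ell$ over $H_j$ is a sequence of rings
\[
\Q H_j=R_0\subseteq R_1\subseteq\dots\subseteq R_\ell\subseteq\D_{H_j}
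\]
with finite sets $Y_i\subseteq R_{i-1}\setminus\{0\}$, such that $R_i$ is generated by $R_{i-1}$ and the elements $hy^{-1}h^{-1}$ for $y\in Y_i$ and $h\in H$.
\end{definition}

Each $R_i$ is invariant under conjugation by all of $H$.
Towers can be concatenated, so the union of all rings in towers over $H_0$ is a division ring containing $\Q H$.
Hence every finite subset of $\D_H$ lies in the last ring of some tower.

\begin{lemma}\label{lem:descend}
Let $(R_i,Y_i)$ be a tower over $H_j$.
Let $Y_i'$ be the set of leading coefficients of elements of $Y_i$, for all orders on $H_j/H_{j+1}$.
Then the sets $Y_i'$ define a tower $(R_i',Y_i')$ over $H_{j+1}$, and every expansion of an element of $R_i$ has its coefficients in $R_i'$.
\end{lemma}
\begin{proof}
The sets $Y_i'$ are finite by (E1).
We induct on $i$, the case $i=0$ being clear.
Since $Y_i\subseteq R_{i-1}$, induction gives $Y_i'\subseteq R_{i-1}'$, so $R_i'$ is defined.

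Fix an order, and let $y\in Y_i$ and $h\in H$.
The element $hyh^{-1}$ lies in $R_{i-1}$, so its expansion has coefficients in $R_{i-1}'$.
Conjugation by $h$ permutes the orders on $H_j/H_{j+1}$.
The leading term of $hyh^{-1}$ is therefore the conjugate by $h$ of the leading term of $y$ for some order.
So its leading coefficient has the form $hy'h^{-1}\cdot g$ with $y'\in Y_i'$ and $g\in H_{j+1}$.
This is a unit of $R_i'$.
By (E2), the expansion of $hy^{-1}h^{-1}$ has coefficients in $R_i'$, and then so does that of every element of $R_i$.
\end{proof}

We call $(R_i',Y_i')$ the \emph{descendant} of the tower.

\begin{proposition}\label{prop:retract}
For every tower of length $\ell$ over $H_j$, there are $d\geq j$ and a $\Q H_d$-linear map $\rho:R_\ell\to\Q H_j$ which is the identity on $\Q H_j$.
\end{proposition}
\begin{proof}
If the descendant of a tower has such a map $\rho'$, then so does the tower.
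Indeed, take $\tau$ from Lemma~\ref{lem:cut} with $L=H_j$ and $N=H_{j+1}$.
For $z\in R_\ell$ we have $\tau(z)=\sum z_ag_a$ with $z_a\in R_\ell'$, by Lemma~\ref{lem:descend}.
We can therefore put $\rho(z)=\sum\rho'(z_a)g_a$.

Now we induct on $\ell$, for all $j$ at once.
The case $\ell=0$ is trivial.
For $\ell\geq1$, let $\Sigma$ be the finite set of elements $g'g^{-1}$, where $g\neq g'$ lie in the support of one element of $Y_1\subseteq\Q H_j$.
The support of a leading coefficient of $y\in\Q H_j$ is a right translate of a subset of the support of $y$.
So $\Sigma$ can only shrink when we pass to the descendant.

As the chain is residual, $H_{j+m}$ misses $\Sigma$ for some $m$.
In the $m$th descendant, the first set then consists of elements of $\Q H_{j+m}$ with one-point support.
These are already units, so the first two rings of that tower coincide.
It is thus a tower of length $\ell-1$, and induction applies.
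\end{proof}

We will use this in the following form, where only the subgroup carrying the matrices needs a residual hypothesis.

\begin{corollary}\label{cor:solve}
Let $(G_j)$ be a $\Q$-chain in $G$, and let $H\leq K\leq G$ with $G_1\leq K$ and $H\cap\bigcap_jG_j=1$.
Let $T$ and $P$ be matrices over $\Q H$, of sizes $\alpha\times\beta$ and $\alpha\times\gamma$.
Suppose that $xT=0$ implies $xP=0$ for $x\in\D_H^\alpha$.
Then for all large $d$ there is a $\Q G_d$-linear map $\sigma:(\Q K)^\beta\to(\Q K)^\gamma$ with
\[
\sigma(xT)=xP\qquad\text{for all }x\in(\Q K)^\alpha.
\]
\end{corollary}
\begin{proof}
The groups $H_j=H\cap G_j$ form a residual $\Q$-chain in $H$.
By linear algebra, $P=TZ$ for a matrix $Z$ over $\D_H$.
Choose a tower over $H_0$ containing the entries of $Z$, and take $\rho$ and $d$ from Proposition~\ref{prop:retract}.
Any larger $d$ also works, so assume $d\geq1$.
For $v\in(\Q H)^\beta$ put $\sigma(v)=\rho(vZ)$, with $\rho$ applied to each entry.
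This is $\Q H_d$-linear, and $\sigma(xT)=\rho(xP)=xP$ for $x\in(\Q H)^\alpha$.

Now $\Q[G_dH]\cong\Q G_d\otimes_{\Q H_d}\Q H$, and $\Q K=\bigoplus_cc\,\Q[G_dH]$, where $c$ runs through a left transversal of $G_dH$ in $K$.
So we may extend $\sigma$ by the rule $\sigma(cgv)=cg\,\sigma(v)$, for $g\in G_d$ and $v\in(\Q H)^\beta$.
The extension is $\Q G_d$-linear because $G_d$ is normal, and it still sends $xT$ to $xP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
If $\cd_\Q G_d<n$ then $b_n^{(2)}(G_d)=0$, and Theorem~\ref{thm:tools}(c) gives $b_n^{(2)}(G)=0$.

Conversely, suppose $b_n^{(2)}(G)=0$.
Then $\partial:P_n\to P_{n-1}$ is injective after tensoring with $\D_G$.
Choose $P'$ and $P''$ such that $P_n\oplus P'$ is free of finite rank and $P_{n-1}\oplus P'\oplus P''$ is free.
The map $\partial\oplus\mathrm{id}_{P'}$ between these modules involves finitely many basis elements, so it is given by a finite matrix $T$, which is injective over $\D_G$.
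Apply Corollary~\ref{cor:solve} with $H=K=G$ and $P$ the identity matrix.
We find that $\partial$ is split injective over some $\Q G_d$.
Its cokernel is then projective over $\Q G_d$, which gives a projective resolution of length $n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $G_\Q^{(d)}$ is free.
Then $G$ is residually $\Q$-solvable because free groups are, and $b_2^{(2)}(G)=0$ by Theorem~\ref{thm:tools}(c).
Conversely, these two conditions make $G$ of type $\mathrm{FP}(\Q)$ by Theorem~\ref{thm:tools}(d).
Theorem~\ref{thm:drop} gives $\cd_\Q G_\Q^{(d)}\leq1$ for some $d$, and this subgroup is free by Theorem~\ref{thm:tools}(b).
\end{proof}

For the rest of the section we assume the hypotheses of Theorem~\ref{thm:test}.
Write $G_d=G_\Q^{(d)}$.
Let $K$ be the kernel of the map $G\to\Z$ sending $t$ to $1$ and each $a_j$ to $0$, so that $G_1\leq K$.
Let $W$ be the free group on the letters $a_{j,h}$ with $-\lambda-\delta\leq h\leq0$.

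We first show that $W$ can play the role of $H$ in Corollary~\ref{cor:solve}.
The use of Strebel's lemma here follows Cochran and Harvey \cite{CH}.

\begin{lemma}\label{lem:window}
The natural map $W\to G/G_\Q^{(\omega)}$ is injective.
\end{lemma}
\begin{proof}
Let $c\in\Q[t^{\pm1}]^k$ have $c_i\neq0$, and let $v$ consist of the first $k$ entries of $cM$.
By Cramer's rule, replacing the $i$th row by $v$ in the determinant $\Delta$ gives $c_i\Delta$.
Thus $v\neq0$ and
\[
\spn(\Delta)\leq\spn(c_i\Delta)\leq\spn(v)+\sum_{l\neq i}\wid(w_l).
\]
It follows that
\begin{equation}\label{eq:wide}
\spn(cM)\geq\wid(w_i)-\delta>\lambda+\delta.
\end{equation}

The group $K$ is presented by all the letters $a_{j,h}$ and all the shifted relators $t^mw_it^{-m}$.
Let $X$ be the complex of this presentation, and let $Y\subseteq X$ be the rose with fundamental group $W$.
The boundary map $C_2(X;\Q)\to C_1(X;\Q)$ is $c\mapsto cM$.
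By \eqref{eq:wide}, the map $C_2(X;\Q)\to C_1(X,Y;\Q)$ is injective.

For $d\geq1$ let $X_d\to X$ be the cover with fundamental group $G_d$, and let $Y_d$ be the preimage of $Y$.
Theorem~\ref{thm:tools}(a), with $\Gamma=K/G_d$, gives $H_2(X_d,Y_d;\Q)=0$.
Let $W_d\leq W$ be the preimage of $G_d$.
It is the fundamental group of a component of $Y_d$, so $H_1(W_d;\Q)\to H_1(G_d;\Q)$ is injective.
Since $W_d$ is free, this says that $W_{d+1}=[W_d,W_d]$.
Free groups are residually solvable, so $\bigcap_dW_d=1$.
\end{proof}

Let $J=(\partial w_i/\partial a_j)_{i,j\leq k}$ be the matrix of Fox derivatives, taken in $\Q G$.
Write $C=(\Q G)^k=\bigoplus_{p\in\Z}C_p$, where $C_p=(\Q K)^kt^p$ is the part of \emph{height} $p$.
Let $C^+$ be the module of formal sums $\sum_px_p$, with $x_p\in C_p$, whose heights are bounded above.
Define $C^-$ in the same way, with heights bounded below.

The dimension count in the next proof is adapted from the inversion of linear systems with delay, due to Sain and Massey \cite{SM}.

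\begin{lemma}\label{lem:oneside}
For all large $d$ there are $\Q G_d$-linear maps $s^\pm:C\to C^\pm$ with $s^\pm(xJ)=x$ for every $x\in C$.
\end{lemma}
\begin{proof}
The hypotheses are symmetric under $t\mapsto t^{-1}$, so we only construct $s^+$.
Conjugating a relator multiplies its row of $J$ on the left by an element of $G$, which does not affect the claim.
We may therefore shift each $w_i$ so that $\Top(w_i)=0$, and rotate it to begin at its first letter of height at least $-\delta$.
Since $w_i$ was peaked, all letters of height at least $-\delta$ now lie in a prefix whose heights are in $[-\lambda,0]$.

An occurrence of $a_{j,h}^{\pm1}$ in $w_i$ contributes $\pm ut^h$ to $J_{ij}$, where $u$ is the prefix ending just before or just after that occurrence.
Hence $J=\sum_{l\geq0}J_lt^{-l}$ with $J_l$ over $\Q K$, and for $l\leq\delta$ the matrix $J_l$ involves only letters with heights in $[-\lambda,0]$.

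For $0\leq q\leq\delta$, let $T_q$ be the block matrix, indexed by $0\leq m,p\leq q$, whose $(m,p)$ block is $t^{-m}J_{p-m}t^m$ if $m\leq p$ and zero otherwise.
Its entries lie in $\Q W$.
If $x=\sum_{m\geq0}x_mt^{-m}$ and $xJ=\sum_{p\geq0}y_pt^{-p}$, with $x_m,y_p\in(\Q K)^k$, then
\begin{equation}\label{eq:toeplitz}
(y_0,\dots,y_q)=(x_0,\dots,x_q)T_q.
\end{equation}

We claim that over $\D_W$, the equation $(x_0,\dots,x_\delta)T_\delta=0$ forces $x_0=0$.
Let $V_q$ be the kernel of $T_q$ over $\D_W$, and let $U_q$ be its projection to the block $x_0$.
Forgetting the last block maps $V_q$ into $V_{q-1}$, so $U_q\subseteq U_{q-1}$.
The kernel of $V_q\to U_q$ is the kernel of $t^{-1}T_{q-1}t$.
This has the same dimension as $V_{q-1}$, by naturality and part (a) of Theorem~\ref{thm:Linnell}.
Therefore
\[
\dim V_\delta=\sum_{q=0}^\delta\dim U_q\geq(\delta+1)\dim U_\delta.
\]

On the other hand, the augmentation of $T_\delta$ describes multiplication by the first $k$ columns of $M$ on $\bigl(\Q[[t^{-1}]]/(t^{-\delta-1})\bigr)^k$.
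By the Smith normal form over $\Q[[t^{-1}]]$, its nullity is at most $-\deg\Delta$, where $\deg$ denotes the greatest exponent.
The least exponent in $\Delta$ is at least $-\sum_i\wid(w_i)$, so $-\deg\Delta\leq\delta$.
Theorem~\ref{thm:Linnell}(c) now gives $\dim V_\delta\leq\delta$.
Thus $U_\delta=0$, as claimed.

By Lemma~\ref{lem:window} we can apply Corollary~\ref{cor:solve} with $H=W$, $T=T_\delta$, and $P$ the projection to $x_0$.
In view of \eqref{eq:toeplitz}, we obtain a $\Q G_d$-linear map $\sigma_0:C\to C_0$ with two properties.
It depends only on the components of heights $-\delta,\dots,0$.
And if $x$ has no component of positive height, then $\sigma_0(xJ)$ is the component of $x$ of height $0$.

Put $\sigma_p(y)=t^p\sigma_0(t^{-p}y)\in C_p$, and define
\[
\sigma(y)=\sum_{p\in\Z}\sigma_p(y),\qquad E(x)=x-\sigma(xJ).
\]
The sum is finite for each $y$, and both maps $C\to C$ are $\Q G_d$-linear because $G_d$ is normal.
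If $x$ is supported in heights at most $p$, then $x$ and $\sigma(xJ)$ agree in all heights at least $p$.
So $E(x)$ is supported in heights at most $p-1$.
Hence
\[
s^+(y)=\sum_{m\geq0}E^m(\sigma(y))
\]
is a well-defined element of $C^+$, and $s^+(xJ)=\sum_mE^m(x-E(x))=x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
For $y\in C$, let $s(y)$ be the part of $s^+(y)$ of non-negative height plus the part of $s^-(y)$ of negative height.
Both parts are finite sums.
So $s:C\to C$ is $\Q G_d$-linear, and $s(xJ)=x$.

Let $\partial:(\Q G)^k\to(\Q G)^{r+1}$ be the second boundary map of the universal cover of the complex of \eqref{eq:pres}.
Since $J$ consists of $k$ of its columns, $\partial$ is split injective over $\Q G_d$.
In particular the complex is aspherical, so $G$ is torsion-free.
Moreover,
\[
0\to\operatorname{coker}\partial\to\Q G\to\Q\to0
\]
is a projective resolution over $\Q G_d$.
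By Theorem~\ref{thm:tools}(b), $G_d$ is free.
\end{proof}

\section{Random groups}

We say that an event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.
Suppose first that $k<r$.
If $k<r-1$, sample further words $w_{k+1},\dots,w_{r-1}$ in the same way.
They will only be used to choose a height function.
With high probability all lengths are at least $n-\sqrt n$.
We condition on such lengths, so that the words are independent and uniform among reduced words of given lengths.

Let $e_i\in\Z^r$ be the image of $w_i$ in the abelianization, and define
\[
\varphi(v)=\det(e_1,\dots,e_{r-1},v).
\]
We view $\varphi$ both as a homomorphism $F_r\to\Z$ killing every $w_i$ and as the vector with entries $\varphi_j=\varphi(x_j)$.
The \emph{height} of a prefix of $w_i$ is its image under $\varphi$.

In $G*\langle t\rangle$ put $a_j=x_jt^{-\varphi_j}$.
This gives a presentation of $G*\langle t\rangle$ of the form \eqref{eq:pres}.
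After a prefix of height $h$, the letter $x_j$ is rewritten as $a_{j,h}$, and $x_j^{-1}$ as $a_{j,h-\varphi_j}^{-1}$.
We will check that this presentation satisfies the hypotheses of Theorem~\ref{thm:test}.

The use of Brownian bridges in this setting comes from Sapir and \v Spakulov\'a \cite{SS}.
Let $f_i:[0,1]\to\mathbb R$ interpolate linearly the heights of the prefixes of $w_i$, divided by $\|\varphi\|\sqrt n$.

\begin{lemma}\label{lem:bridge}
With high probability $\varphi_r\neq0$.
Each $f_i$ converges in distribution to a non-zero multiple of a standard Brownian bridge.
\end{lemma}
\begin{proof}
The letters of $w_i$ form a stationary, irreducible, aperiodic Markov chain.
As steps in $\Z^r$ they have mean $0$ and covariance $I/r$, and the expected step after a step $v$ is $v/(2r-1)$.
By the functional central limit theorem for finite Markov chains, the paths of the $w_i$, divided by $\sqrt n$, converge to independent Brownian motions $B_i$ with covariance
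\[
\frac1r\Bigl(1+2\sum_{m\geq1}(2r-1)^{-m}\Bigr)I=\frac{I}{r-1}.
\]
Jointly with them, $\varphi/\|\varphi\|$ converges to a unit normal $\xi$ of $B_1(1),\dots,B_{r-1}(1)$.
By rotational symmetry $\xi_r\neq0$ almost surely, which gives the first claim.

The limit of $f_i(s)$ is $\langle\xi,B_i(s)\rangle=\langle\xi,B_i(s)-sB_i(1)\rangle$.
The bridge $B_i(s)-sB_i(1)$ is independent of all the endpoints, and hence of $\xi$.
This gives the second claim.
\end{proof}

So the widths of the relators have order $\|\varphi\|\sqrt n$.
The defect is much smaller.

\begin{lemma}\label{lem:defect}
With high probability, $\Delta\neq0$ and $\delta\leq2k(n^{1/4}+5)\|\varphi\|$.
\end{lemma}
\begin{proof}
For $i\leq k$, cut $w_i$ into consecutive blocks of five letters, with at most four letters left over.
Call a block a \emph{switch} if, for some letter $y$, it reads
\[
y\,x_i\,x_ix_r\,x_i\qquad\text{or}\qquad y\,x_i\,x_rx_i\,x_i.
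\]
Given any earlier letters, a block is a switch with probability at least $(2r)^{-5}$.
By Chernoff's inequality and a union bound, with high probability every subword of length $\lfloor n^{1/4}\rfloor$ contains at least $n^{1/5}$ switches.

Flipping a switch from one form to the other keeps the word reduced.
It changes neither $\varphi$ nor the heights at block boundaries.
Condition on everything except the forms of the switches, which are then independent fair coins.
We may assume that $\varphi_r\neq0$ and that switches are as frequent as above.

Suppose the two exchanged letters of a switch in $w_i$ follow a prefix of height $h$.
Since $r>k$, the only effect of a flip on the first $k$ columns of $M$ is to change $M_{ii}$ by $\pm t^h(1-t^{\varphi_r})$.

Let $m_i$ be the greatest height of a block boundary in $w_i$, so that $\Top(w_i)\leq m_i+5\|\varphi\|$.
Select at least $n^{1/5}$ switches in a subword of length $\lfloor n^{1/4}\rfloor$ adjacent to such a boundary.
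Each selected switch $b$ has height $h_b\geq m_i-n^{1/4}\|\varphi\|$.

Let $\Delta_i$ be the upper left $i\times i$ minor of $M$, with $\Delta_0=1$.
Reveal the switches of $w_1,\dots,w_{i-1}$, and suppose that $\Delta_{i-1}\neq0$.
Reveal also the unselected switches of $w_i$.
Then $\Delta_i$ is a fixed Laurent polynomial plus
\[
\sum_b\varepsilon_bv_b,\qquad v_b=t^{h_b}(1-t^{\varphi_r})\Delta_{i-1},
\]
where the $\varepsilon_b\in\{0,1\}$ are independent and fair.
Each $v_b$ has degree at least
\[
\theta=\deg\Delta_{i-1}+m_i-n^{1/4}\|\varphi\|,
\]
so it is non-zero modulo the subspace spanned by the $t^h$ with $h<\theta$.

By the Littlewood--Offord inequality of Erd\H os \cite{Er}, a random subset sum of $m$ non-zero vectors in a rational vector space takes any given value with probability at most $m^{-1/2}$.
(Apply a linear functional which kills none of the vectors.)
So with probability at least $1-n^{-1/10}$ we have $\Delta_i\neq0$ and $\deg\Delta_i\geq\theta$.

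Taking $i=1,\dots,k$ in turn, we find that with high probability $\Delta\neq0$ and
\[
\deg\Delta\geq\sum_i\Top(w_i)-k(n^{1/4}+5)\|\varphi\|.
\]
The same argument at the lowest block boundaries shows that the least exponent of $\Delta$ is at most $\sum_i\Bot(w_i)+k(n^{1/4}+5)\|\varphi\|$.
Subtracting gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $k<r$, and write $u=\|\varphi\|\sqrt n$.
By Lemma~\ref{lem:defect}, $\delta/u\to0$ in probability.
Let $\lambda\geq\delta$ be least such that $w_1,\dots,w_k$ are $(\delta,\lambda)$-peaked.

Suppose that continuous functions $g_n$ converge uniformly on $[0,1]$ to a function with a unique maximum point, and that $\epsilon_n\to0$.
Then the smallest interval containing all points where $g_n\geq\max g_n-\epsilon_n$ shrinks to that point, and the oscillation of $g_n$ on it tends to $0$.
Almost surely, a Brownian bridge has a unique maximum point and a unique minimum point.
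The height of a letter differs from those of the adjacent prefixes by at most $u/\sqrt n$.
So Lemma~\ref{lem:bridge} and Skorokhod's representation theorem show that $\lambda/u\to0$ in probability.

Meanwhile $\wid(w_i)/u$ converges in distribution to the range of the bridge, which is almost surely positive.
Thus with high probability $\wid(w_i)>\lambda+2\delta$ for all $i\leq k$.
By Theorem~\ref{thm:test}, $(G*\langle t\rangle)_\Q^{(d)}$ is free for some $d$.
So is its subgroup $G_\Q^{(d)}$.

Now let $k\geq r$.
With high probability the cyclically reduced relators satisfy $C'(1/6)$ and are not proper powers, so $G$ is infinite and the presentation is aspherical (see \cite[\S2]{KKW}).
Then
\[
b_2^{(2)}(G)\geq\chi(G)=1-r+k>0.
\]
By Theorem~\ref{thm:tools}(c), $G$ is not free-by-solvable.
\end{proof}

\section{Alternating knots}

The case $\delta=\lambda=0$ of Theorem~\ref{thm:test} is worth stating separately.

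\begin{corollary}\label{cor:HNN}
Let $u_1,\dots,u_r$ and $v_1,\dots,v_r$ be words in $a_1,\dots,a_r$, and suppose that each list is linearly independent in the abelianization.
Then
\[
G=\langle t,a_1,\dots,a_r\mid tu_it^{-1}=v_i,\ 1\leq i\leq r\rangle
\]
is free-by-solvable.
\end{corollary}
\begin{proof}
Each relator $(tu_it^{-1})v_i^{-1}$ has width $1$ and is $(0,0)$-peaked.
We have $\Delta=\det(tU-V)$, where $U$ and $V$ are the two matrices of exponent sums.
Both are invertible over $\Q$, so $\spn(\Delta)=r$ and $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
We may assume the knot is non-trivial.
Apply Seifert's algorithm to a reduced alternating or positive diagram.
This gives a surface, of genus $g$ say, whose complement has free fundamental group of rank $r=2g$.
By van Kampen's theorem the knot group has a presentation of the form in Corollary~\ref{cor:HNN}, where $u_i$ and $v_i$ are the two push-offs of a basis of the fundamental group of the surface.

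Here $\det(tU-V)$ is the Alexander polynomial.
Its span is $2g$, by Crowell \cite{Cr} and Murasugi \cite{Mu} for alternating diagrams and by Cromwell \cite{Cm} for positive ones.
So $\det U$ and $\det V$ are non-zero, and Corollary~\ref{cor:HNN} applies.
\end{proof}

Not every knot group is residually solvable: when the Alexander polynomial is $1$, the commutator subgroup is perfect.
The main result still applies to those that are.

\begin{corollary}
A knot group is residually solvable if and only if it is free-by-solvable.
\end{corollary}
\begin{proof}
A knot group has cohomological dimension at most two and vanishing $L^2$-Betti numbers \cite[Thm.~4.1]{Lu}.
Its derived series and rational derived series agree \cite{St}.
Now use Theorem~\ref{thm:main}.
\end{proof}

\section{Further directions}

The least $d$ for which $G^{(d)}$ is free is proposed as an isomorphism invariant in \cite{KOO}.
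Our proofs give no uniform bound on it.

\begin{question}
Does this invariant have a limiting distribution for random groups of deficiency one?
Is it bounded on alternating knots?
\end{question}

Theorem~\ref{thm:random} settles Question~\ref{q:random} for free-by-solvability, and for residual solvability when $k<r$.
It does not exclude residual solvability when $k\geq r$.

\begin{question}
For $k\geq r$, is a random group residually solvable with positive asymptotic probability?
\end{question}

Finally, Lemma~\ref{lem:cut} needs orders, so it says nothing about series whose factors have torsion.

\begin{question}
Let $G$ be finitely generated and residually solvable, with cohomological dimension two and $b_2^{(2)}(G)=0$.
Must $G$ be free-by-solvable?
\end{question}

\end{document}
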